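\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bproof}{\noindent{\bf Proof: }}
\newcommand{\eproof}{\hfill $\Box$\medskip}
\newcommand{\bremark}{\noindent{\bf Remark: }}
\newcommand{\e}{\varepsilon}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\lust}{\mathrm{lust}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{Cotype 2 and a Characterization of Hilbert Space\\ by Local Unconditional Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Banach space all of whose subspaces have local unconditional structure is of cotype 2. It follows that a Banach space is isomorphic to a Hilbert space if and only if all its subspaces and all its quotients have local unconditional structure. The underlying finite dimensional estimates are polynomial and independent of the dimension.
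\end{abstract}

\section*{Introduction}

The purpose of this paper is to show that a Banach space is isomorphic to a Hilbert space as soon as all its subspaces and all its quotients have local unconditional structure (l.u.st.) in the sense of Gordon and Lewis \cite{GL}. In particular, $\ell_2$ is the only infinite dimensional space whose subspaces and quotients all have unconditional bases. The two halves of the hypothesis work separately: the subspaces give cotype 2 and the quotients give type 2.

Let $\lambda(X)$ be the supremum of the l.u.st.\ constants of the finite dimensional subspaces of $X$, and let $C_2(X)$ be the Gaussian cotype 2 constant. Our main result, Theorem \ref{thm-main}, is that
\[
C_2(X)\le (2\lambda(X))^C
\]
for every Banach space $X$, where $C$ is an absolute constant. For $n$-dimensional $X$ it yields
\[
d(X,\ell_2^n)\le \big(2\lambda(X)\lambda(X^*)\big)^C .
\]

Constants of Gordon--Lewis type are known to control volume ratios; see Gordon, Junge and Nielsen \cite{GJN} and the references there. When applied to all subspaces, an argument of Figiel and Johnson \cite{FJ} gives weak cotype 2, which amounts to uniformly bounded volume ratios \cite{MP}. Such estimates cannot distinguish a weak Hilbert space from a Hilbert space. A second method, based on two-dimensional decompositions, was developed by Johnson, Lindenstrauss and Schechtman \cite{JLS}, Ketonen \cite{Ke} and Borzyszkowski \cite{B}. With it Komorowski and Tomczak-Jaegermann obtained the results closest to ours: a space whose subspaces all have unconditional bases is saturated with copies of $\ell_2$ \cite{KT1}, and $X$ is Hilbertian if all subspaces of $\ell_2(X)$ have l.u.st.\ \cite{KT2}. Here we work inside $X$ itself, and random sampling takes the place of the copies of $X$ available in $\ell_2(X)$.

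Unconditionality is essential, since Johnson \cite{J} constructed a non-Hilbertian space whose subspaces and quotients all have bases. It is asked in \cite{KT1} whether unconditional bases in the subspaces alone force $X$ to be Hilbertian. We obtain this for spaces of type 2 and for weak Hilbert spaces, and do not treat the general case. An example of Casazza and Kalton \cite{CK} shows that unconditional decompositions of bounded dimension cannot give it in general.

The paper is arranged as follows.

Section \ref{sec-1} contains an averaged form of the criterion of \cite{JLS,Ke,B,KT1} and two applications to sums of independent random vectors. The first says that sufficiently concentrated independent Gaussian vectors add up as in a Hilbert space.

In Section \ref{sec-2} we extend the argument of \cite{FJ} from one scale of dimensions to an exponentially wide range of scales.

In Section \ref{sec-3} these ranges are joined by a martingale argument, which proves the main estimate. The characterizations of Hilbert space are derived in Section \ref{sec-4}.

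\setcounter{section}{-1}
\section{Notation and Preliminaries}

All spaces are real and all subspaces are closed. Our general references are \cite{DJT}, \cite{P2} and \cite{TJ}. The letters $C\ge1$ and $0<c\le1$ denote absolute constants which may change from line to line. We write $(\e_i)$ for independent random signs, $(g_i)$ for independent standard Gaussian variables, and $|\cdot|$ for a Euclidean norm. Apart from Gaussian ones, random vectors take finitely many values. For $(y_i)_{i\in I}$ in a Banach space and $x\in\bR^I$ we put
\[
y[x]=\Big(\bE\big\|\sum_i\e_ix_iy_i\big\|^2\Big)^{1/2}.
\]

A space $X$ has l.u.st.\ if the inclusions of its finite dimensional subspaces factor, with uniformly bounded products of norms, through finite dimensional spaces with 1-unconditional bases. The best bound is $\lust(X)$. The property passes to duals and to complemented subspaces \cite[Chapter 17]{DJT}. If $Z\subseteq X$ is finite dimensional, there are finitely many $z_k\in Z$, $z_k^*\in Z^*$ such that
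\begin{equation}\label{eq-lust}
y=\sum_kz_k^*(y)z_k,\qquad \sum_k|z_k^*(y)|\,|y^*(z_k)|\le2\lambda(X)\|y\|\,\|y^*\|\qquad(y\in Z,\ y^*\in Z^*).
\end{equation}

Let $u:\ell_2^n\to X$ and let $G=\sum g_iue_i$ be the associated Gaussian vector. We put $\ell(G)=\ell(u)=(\bE\|G\|^2)^{1/2}$ and $\sigma(G)=\|u\|$. Then $C_2(X)$ is the best constant in $\pi_2(u)\le C_2(X)\ell(u)$. It is finite exactly when $X$ has cotype 2.

The Gaussian $K$-convexity constant $K(X)$ decreases on passing to subspaces. For finite dimensional $X$ and $v:\ell_2^n\to X^*$ we have
\begin{equation}\label{eq-K}
\ell(v)\le K(X)\sup\{\tr(u^*v)\mid \ell(u)\le1\}.
\end{equation}
Hence for every $u$ there is a $v$ with $\ell(v)\le K(X)$ and $\tr(u^*v)=\ell(u)$. By a theorem of Pisier, $K(X)\le C\log(1+d(X,\ell_2^{\dim X}))$; see \cite[Chapters 2 and 3]{P2}.

By the definition of $\pi_2$ and Pietsch's theorem,
\begin{equation}\label{eq-pi}
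\pi_2(u)^2=\max\sum_i\|x_i\|^2=\min\sum_j|ue_j|^2 .
\end{equation}
The maximum is over the finite families with $\sum x_i\otimes x_i=\bE\,G\otimes G$, and the minimum is over the Euclidean norms on the range of $u$ which dominate $\|\cdot\|$. For a random functional $x^*$ let $s_k(x^*,u)$ be the singular numbers of the operator $z\mapsto x^*(uz)$ from $\ell_2^n$ to $L_2$. Choosing norming functionals in (\ref{eq-pi}) gives
\begin{equation}\label{eq-sing}
\pi_2(u)=\sup\Big\{\sum_ks_k(x^*,u)\ \Big|\ \bE\|x^*\|^2\le1\Big\}.
\end{equation}

We use Dvoretzky's theorem in Milman's form \cite[Chapter 4]{P2}: if $q\le|\cdot|$ is a seminorm on $\bR^n$ with mean $a$ on the sphere, then $\frac a2|x|\le q(x)\le 2a|x|$ on a subspace of dimension at least $ca^2n$. We also use the matrix deviation inequality \cite[Theorem 9.1.1]{V}: for a standard Gaussian $m\times n$ matrix $\Gamma$ and a bounded set $S\subseteq\bR^n$,
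\begin{equation}\label{eq-dev}
\bE\sup_{x\in S}\big||\Gamma x|-\sqrt m\,|x|\big|\le C\,\bE\sup_{x\in S}\big|\sum_i g_ix_i\big| .
\end{equation}

Several statements concern a finite dimensional space with a Euclidean norm such that
\begin{equation}\label{eq-delta}
\delta|x|\le\|x\|\le|x|\qquad(x\in X),\qquad\mbox{where }0<\delta\le\tfrac12 .
\end{equation}
We then identify functionals with vectors, so that $|x^*|\le\|x^*\|\le\delta^{-1}|x^*|$. Given $\Lambda\ge1$, we put $L=C\Lambda\log(1/\delta)$, with $C$ so large that $L\ge2\Lambda K(X)$.

\section{Sums of Independent Random Vectors}
\label{sec-1}

In this section $X$ is finite dimensional and $\Lambda\ge\lambda(X\oplus_2\ell_2)$. The first lemma rests on the idea of \cite{JLS,Ke,B,KT1} that three lines in a plane cannot all be coordinate axes. It requires no unconditionality of the vectors involved.

\begin{lemma}\label{lem-three}
Let $(y_i)_{i\in I}$ and $(y_i')_{i\in I}$ be finite families in $X$ and let $\tau\ge1$. There is a partition $I=I_0\cup I_1\cup I_2$ such that for all $x,\xi\in\bR^I$ and all $(\phi_i)_{i\in I}\subseteq X^*$ the following hold.
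\begin{itemize}
\item[(i)] $\tau\sum_{i\in I_0}|x_i\xi_i|\le C\Lambda|\xi|\,(y[x]+y'[x]+|x|)$.
\item[(ii)] $\sum_{i\in I_1}|x_i\xi_i|\le C\Lambda(\phi[\one]+\Delta)(y'[x]+\tau|x|)$, where
\[
\Delta^2=\sum_i(\phi_i(y_i)-\xi_i)^2+\sum_{i\ne j}\phi_i(y_j)^2+\sum_{i,j}\phi_i(y_j')^2 .
\]
\item[(iii)] Statement (ii) holds for $I_2$ with $y$ and $y'$ interchanged.
\end{itemize}
\end{lemma}

\bproof
Let $Z=(\bR^2)^I$ with the norm
\[
\|(a_i,b_i)_i\|^2=\big\|\sum_i(a_iy_i+b_iy_i')\big\|^2+|a|^2+|b|^2+\tau^2|a+b|^2 .
\]
It embeds isometrically in $X\oplus_2\ell_2$, so we may take $z_k,z_k^*$ as in (\ref{eq-lust}). On $\bR^2$ consider the functionals $f_0=a+b$, $f_1=a$, $f_2=b$ and the vectors $h_0=(1,-1)$, $h_1=(0,1)$, $h_2=(1,0)$. For $v=(a,b)$ and $w=(a',b')$ put
\[
Q=\sum_{r=0}^2|f_r(v)|\,|\langle w,h_r\rangle|=|(a+b)(a'-b')|+|ab'|+|ba'|.
\]
Then $|aa'-bb'|\le Q$, and so $\langle v,w\rangle^2=(aa'-bb')^2+4ab'ba'\le2Q^2$. Since $\sum_k\langle z_k(i),z_k^*(i)\rangle=2$ for each $i$, we can place $i$ in a set $I_r$ for which
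\[
\sum_k|f_r(z_k(i))|\,|\langle z_k^*(i),h_r\rangle|\ge\tfrac13 .
\]
The inequalities of Cauchy--Schwarz and Khintchine and (\ref{eq-lust}) give
\begin{align*}
\sum_{i\in I_r}|x_i\xi_i|&\le3\sum_k\Big(\sum_ix_i^2\langle z_k^*(i),h_r\rangle^2\Big)^{1/2}\Big(\sum_i\xi_i^2f_r(z_k(i))^2\Big)^{1/2}\\
&\le C\Lambda\ \bE\|(\e_ix_ih_r)_i\|_Z\ \bE\|(\e_i\xi_if_r)_i\|_{Z^*}.
\end{align*}
For $r=0$ the two expectations are at most $y[x]+y'[x]+2|x|$ and $|\xi|/\tau$. For $r=1$ the first is at most $y'[x]+2\tau|x|$. The functional $\sum\e_i\xi_ia_i$ differs from $(\sum_i\e_i\phi_i)(\sum_j(a_jy_j+b_jy_j'))$ by a functional of $(a,b)$ whose Euclidean norm has mean square $\Delta^2$. So the second expectation is at most $\phi[\one]+\Delta$. The case $r=2$ is symmetric.
\eproof

\begin{lemma}\label{lem-gauss}
There is a $D$ with $2\le D\le C\Lambda K(X)$ and the following property. Let $\theta>0$ and let $G_i,G_i'$, $i\in I$, be independent Gaussian vectors in $X$ with
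\[
\sum_i\big(\sigma(G_i)^2+\sigma(G_i')^2\big)\le(\theta/D)^2 .
\]
Put $N_0(x)=\theta|x|$, $N_1(x)=\ell(\sum x_iG_i)$ and $N_2(x)=\ell(\sum x_iG_i')$. Then there is a partition $I=I_0\cup I_1\cup I_2$ such that
\[
N_r(x)\le D\sum_{s\ne r}N_s(x)\qquad\mbox{whenever $x$ is supported in $I_r$.}
\]
\end{lemma}

\bproof
Let $\tau=C_1\Lambda$ with $C_1$ large, and let $D\ge\tau$. By homogeneity we may assume $\theta=\tau$. Write $G_i=u_i\gamma_i$ and $G_i'=u_i'\gamma_i'$ with independent standard Gaussian vectors $\gamma_i,\gamma_i'$. Lemma \ref{lem-three}, applied to $y_i=G_i$ and $y_i'=G_i'$, gives a random partition; we take the first admissible one in a fixed ordering. Place $i$ in a set $I_r$ such that it belongs to the $r$-th random part with probability at least $1/3$.

If $x$ is supported in $I_0$, the expectation of (i) with $\xi=x$ gives $\tau|x|\le C\Lambda(N_1(x)+N_2(x)+|x|)$. The last term is absorbed when $C_1$ is large.

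Let $x$ be supported in $I_1$. By (\ref{eq-K}) there are operators $v_i$ into $X^*$ such that $\ell(\sum v_i\gamma_i)\le K(X)$ and $\sum x_i\xi_i=N_1(x)$, where $\xi_i=\tr(u_i^*v_i)$. Put $\phi_i=v_i\gamma_i$. Then $\bE\phi[\one]^2\le K(X)^2$. Moreover $\phi_i(G_i)$ has mean $\xi_i$ and variance at most $2\|u_i^*v_i\|_{\HS}^2$, while $\bE\phi_i(G_j)^2=\|u_j^*v_i\|_{\HS}^2$ for $i\ne j$. Since
\[
\sum_i\|u_j^*v_i\|_{\HS}^2=\bE\big|u_j^*\big(\sum_iv_i\gamma_i\big)\big|^2\le\sigma(G_j)^2K(X)^2,
\]
and likewise for $u_j'$, we get $\bE\Delta^2\le2K(X)^2$. The expectation of (ii) now gives $N_1(x)\le C\Lambda K(X)(N_2(x)+\tau|x|)$. The set $I_2$ is treated in the same way.
\eproof

In the next proof both families are built from one sequence. Each early block of the sequence is paired with independent copies of a combination of later terms.

\begin{theorem}\label{thm-gauss}
Let $G_1,\dots,G_T$ be independent Gaussian vectors in $X$ with $\ell(G_t)=1$ and $\sigma(G_t)\le t^{-2}$. Then, with $D$ as in Lemma \ref{lem-gauss},
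\[
D^{-C}|x|\le\ell\big(\sum_tx_tG_t\big)\le D^C|x|\qquad(x\in\bR^T).
\]
\end{theorem}

\bproof
The norm $N(x)=\ell(\sum x_tG_t)$ is 1-unconditional and normalized. We may therefore restrict attention to the indices $t>t_0=\lceil200D^3\rceil$.

Suppose that $z_k$ are disjointly supported vectors with $N(z_k)=1$, and that $J_k$ are disjoint sets of indices, each $J_k$ preceding the support of $z_k$. Put $I=\bigcup J_k$. For $i\in J_k$ let $G_i'$ be a fresh independent copy of $\sum_tz_k(t)G_t$. Then
\begin{equation}\label{eq-N2}
N_2(x)=N\big(\sum_k|x\one_{J_k}|z_k\big),\qquad \sigma(G_i')^2\le\sum_{t>i}t^{-4}\le i^{-3}.
\end{equation}
We shall apply Lemma \ref{lem-gauss} twice, to $(G_i')$ and a multiple of $(G_i)$. Both times its hypothesis follows from (\ref{eq-N2}) and the choice of $t_0$.

{\it The lower estimate.} Put $\alpha=(10D)^{-2}$ and $\eta=\alpha^2/10$. Suppose that $\mu$ is a probability vector with $N(\sqrt\mu)\le\eta$. Call a non-empty subset $A$ of its support deficient if
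\[
N(\sqrt\mu\,\one_A)\le\alpha\sqrt{\mu(A)} .
\]
Every set of measure at least $1/2$ is deficient. Hence there are disjoint deficient sets $A_k$, each minimal under inclusion, of total measure at least $1/2$. The points of $A_k$ have measure at most $\alpha^2\mu(A_k)$. We can thus split $A_k$ into an initial segment $J_k$ and a final segment $J_k'$, both of measure at least $\mu(A_k)/3$. Let $z_k$ be the $N$-normalization of $\sqrt\mu\,\one_{J_k'}$. By minimality $J_k'$ is not deficient, so (\ref{eq-N2}) gives $N_2(\sqrt\mu\,\one_I)\le2\eta/\alpha$.

Apply Lemma \ref{lem-gauss} with $N_0=\alpha^{1/2}|\cdot|$ and $N_1=\alpha^{-1/2}N$. Testing unit vectors shows that $I_1$ is empty. Testing $\sqrt\mu\,\one_{I_2\cap J_k}$ gives $\mu(I_2\cap J_k)\le4D^2\alpha\,\mu(A_k)$, so $\mu(I_2)\le1/25$. Testing $\sqrt\mu\,\one_{I_0}$ gives $\sqrt{\mu(I_0)}\le3D\eta\alpha^{-3/2}=3/100$. This contradicts $\mu(I)\ge1/6$.

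{\it The upper estimate.} For a set $A$ let $\rho(A)$ be the supremum of $N(x)/|x|$ over the vectors supported in $A$. Adding one index increases $\rho$ by at most 1. Put $R=9D^3$ and divide the indices into successive intervals $A_1,\dots,A_q$ with $\rho(A_k)\le R+1$ for all $k$ and $\rho(A_k)\ge R$ for $k<q$. Let $S$ be the maximum of $N(\sum a_kz_k)$ over $|a|=1$ and over $z_k$ supported in $A_k$ with $N(z_k)=1$. Then $N\le(R+1)S|\cdot|$.

Fix $a_k,z_k$ attaining $S$ and put $J_k=A_{k-1}$ for $k\ge2$. Apply Lemma \ref{lem-gauss} with $N_0=3D|\cdot|$ and $N_1=N/(2D)$. Unit vectors show that $I_0$ is empty. If $J_k\subseteq I_1$, then $\rho(J_k)\le2D^2(1+3D)<R$, which is false. So we can choose $i_k\in J_k\cap I_2$. Testing $\sum_{k\ge2}a_ke_{i_k}$, whose $N$-norm is at most $S$, we obtain
\[
S-1\le S/2+3D^2 .
\]
Thus $S\le8D^2$.
\eproof

\begin{corollary}\label{cor-gauss}
For arbitrary independent Gaussian vectors $G_1,\dots,G_T$ in $X$ put $\kappa=\sum_tt^2\sigma(G_t)$. Then
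\[
\sum_t\ell(G_t)^2\le D^C\ell\big(\sum_tG_t\big)^2+\kappa^2,\qquad \ell\big(\sum_tG_t\big)^2\le D^C\sum_t\ell(G_t)^2+2\kappa^2 .
\]
\end{corollary}

\bproof
Apply the theorem to the normalizations of those $G_t$ for which $\ell(G_t)>t^2\sigma(G_t)$. The $\ell$-norms of the others sum to at most $\kappa$.
\eproof

The second application compares the rows and the columns of a random array. Two-parameter arrays are also used in the construction of \cite{KT2}.

\begin{lemma}\label{lem-array}
Assume (\ref{eq-delta}). Let $y_1,\dots,y_m$ be random vectors with $|y_b|\le1$ and $\bE\,y_b\otimes y_b\le(\delta/m)^2\mathrm{Id}$, which are either independent or almost surely orthogonal. Let $(y_b^{(a)})_{b\le m}$, $a=1,2,\dots$, be independent copies of this family. If
\[
\sum_{b=1}^m\bE\|y_b\|^2\le\beta m,\qquad\sum_{b=1}^m\bE\big\|\sum_{a=1}^mg_ay_b^{(a)}\big\|^2\le\beta m^2,
\]
then $\bE\|\sum_bg_by_b\|^2\le L^C(\beta+\delta)^cm$.
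\end{lemma}

\bproof
Write $\bE\|\sum g_by_b\|^2=\kappa m$ and $K=K(X)$. Since $\kappa\le1$, we may assume $\beta+\delta\le1$. For each value of $(y_b)$ use (\ref{eq-K}) to choose functionals $\phi_b$ with
\[
\ell\big(\sum g_b\phi_b\big)\le K\sqrt m,\qquad\sum\phi_b(y_b)=\sqrt m\,\ell\big(\sum g_by_b\big)\ge\ell\big(\sum g_by_b\big)^2 .
\]
In particular $\sum|\phi_b|^2\le K^2m$. Put $w_b=\min(|\phi_b(y_b)|,1)$ and $h=m^{-1}\sum\bE w_b$. From $s^2\le\min(s,1)(s+s^2)$ and the Cauchy--Schwarz inequality we get $\kappa^2\le2K^2h$. The Gram matrix of $(y_b)$ has expected norm at most 2; in the independent case, estimate its off-diagonal part by the Hilbert--Schmidt norm. Hence
\begin{equation}\label{eq-off}
\bE\sum_{b,b'}\phi_b(y_{b'})^2\le2K^2m .
\end{equation}

Put $p=(\beta+\delta)^{1/4}$ and $\tau=p^{-1/4}$. Let $I$ contain each pair $(a,b)\in\{1,\dots,m\}^2$ independently with probability $p$. Apply Lemma \ref{lem-three} to
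\[
Y_{ab}=p^{-1}y_b^{(a)},\qquad Y_{ab}'=p^{-1}y_a^{(m+b)}\qquad((a,b)\in I).
\]
Put $w_{ab}=w_b^{(a)}$ and $w_{ab}'=w_a^{(m+b)}$. By independence,
\begin{equation}\label{eq-count}
pm^2h^2=\bE\sum_{i\in I}w_iw_i'\le\bE|I_0|+\bE\sum_{i\in I_1}w_i+\bE\sum_{i\in I_2}w_i' .
\end{equation}
By (i), each $i\in I_0$ satisfies $\tau\le C\Lambda(\|Y_i\|+\|Y_i'\|+1)$. As $\beta\le p^4$, this gives $\bE|I_0|\le C\Lambda\tau^{-1}pm^2$.

For fixed $a$, use (ii) with the indicator $x^a$ of the $a$-th row of $I$. On this row take the functionals $\phi_b^{(a)}$ and $\xi_{ab}=\phi_b^{(a)}(Y_{ab})$, and take zero elsewhere. Two distinct entries of the row both belong to $I$ with probability $p^2$, and all the other vectors are independent of the functionals. So (\ref{eq-off}) and the bound on the covariances give
\[
\bE\Delta^2\le2K^2m+p^{-2}\cdot2m^2(\delta/m)^2K^2m\le4K^2m .
\]
Also $\sum_a\bE\,Y'[x^a]^2\le Cp^{-2}\beta m^2\le Cpm^2$ and $\sum_a\bE|x^a|^2=pm^2$. Summing over $a$ with the Cauchy--Schwarz inequality, we find
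\[
\bE\sum_{i\in I_1}w_i\le p\cdot C\Lambda\cdot Km\cdot\tau\sqrt p\,m .
\]
The last term of (\ref{eq-count}) has the same bound. Thus $h^2\le C\Lambda Kp^{1/4}$, and the lemma follows.
\eproof

\section{Kashin Subspaces and 2-Summing Norms}
\label{sec-2}

In this section $X$ is finite dimensional and we only need $\Lambda\ge\lambda(X)$. We begin with a version of Kashin's theorem.

\begin{lemma}\label{lem-kashin}
Let $h_1,\dots,h_N$ be orthonormal functions on a finite probability space with $\sum h_i^2\le\theta N$, let $P$ be the orthogonal projection onto their span, and let $M\ge1$. This span has a subspace $F$ with $\dim F\ge N/2$ such that
\[
\|Ph\|_2\le C\,\dist(Ph,F)+C\theta^{1/2}M^{-1/4}\|h\|_2\qquad\mbox{whenever }\bP(h\ne0)\le1/M .
\]
\end{lemma}

\bproof
The case $N=1$ is immediate. Otherwise let $S$ consist of the vectors $Ph$ with $h$ as above and $\|h\|_2\le1$. By H\"older's inequality the expectation on the right of (\ref{eq-dev}) is at most
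\[
M^{-1/4}\,\bE\big\|\sum g_ih_i\big\|_4\le CM^{-1/4}\sqrt{\theta N}.
\]
Take $m=\lfloor N/2\rfloor$. There is then a matrix $\Gamma$ with $\|\Gamma\|\le C\sqrt N$ and $\sqrt m\,|x|\le|\Gamma x|+CM^{-1/4}\sqrt{\theta N}$ on $S$. Put $F=\ker\Gamma$.
\eproof

\begin{lemma}\label{lem-scales}
Let $u:\ell_2^n\to X$ and $\bE\|x^*\|^2\le1$. Let $J_1,\dots,J_T$ be disjoint sets of indices and $a_j=\min_{k\in J_j}s_k(x^*,u)$. There are an integer $M\le CT^4$ and a random functional $y^*$, with $\|y^*\|\le\sqrt2$ and $\bE\,y^*\otimes y^*=\bE\,x^*\otimes x^*$, whose independent copies satisfy
\[
\sum_{j=1}^T|J_j|a_j\le C\Lambda\,\ell(u)\ \bE\Big\|\frac1{\sqrt M}\sum_{m=1}^M\e_my_m^*\Big\| .
\]
\end{lemma}

\bproof
We may assume that all $a_j>0$. After composing $u$ with a contraction we have $x^*(ue_k)=a_jh_k$ for $k\in J_j$, where the $h_k$ are orthonormal. Choose a probability density
\[
\rho\ge\frac12\|x^*\|^2+\frac1{2T}\sum_j\frac1{|J_j|}\sum_{k\in J_j}h_k^2 .
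\]
Pass to the measure $\rho\,d\bP$, put $y^*=x^*/\sqrt\rho$, and replace $h_k$ by $h_k/\sqrt\rho$. Lemma \ref{lem-kashin} now applies to each block with $\theta=2T$ and $M=\lceil C_1T^4\rceil$. Let $P_j$ and $F_j$ be the resulting projections and subspaces.

Let $\zeta\in\bigoplus F_j$. Choose $b$ with $\bP(|\zeta|>b)\le1/M\le\bP(|\zeta|\ge b)$, and write $\zeta=h+r$ with $r=\zeta\one_{\{|\zeta|\le b\}}$. Since $\dist(P_jh,F_j)\le\|P_jr\|_2$, summation of squares gives
\[
\|\zeta\|_2\le C\|r\|_2+CTM^{-1/4}\|\zeta\|_2 .
\]
For large $C_1$ it follows that $\|\zeta\|_2\le C\|r\|_2$.

Let $\bar\zeta=M^{-1/2}\sum\e_m\zeta_m$, where the $\zeta_m$ are independent copies of $\zeta$, and define $\bar r$ and $\bar y^*$ in the same way. With probability at least $1/2$ some $|\zeta_m|\ge b$, so $\bE|\bar\zeta|\ge b/(2\sqrt M)$. If $\|r\|_2\ge b/\sqrt M$, then $\bE\bar r^4\le4\|r\|_2^4$, and hence $\bE|\bar\zeta|\ge\bE|\bar r|\ge\|r\|_2/2$. In both cases $\bE|\bar\zeta|\ge c\|\zeta\|_2$.

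Let $F\subseteq\ell_2(\bigcup J_j)$ be the subspace corresponding to $\bigoplus F_j$, and let $A:F\to F$ multiply the $j$-th block by $a_j$. We have shown that $\bE|\bar y^*(uz)|\ge c|Az|$ for $z\in F$. Apply (\ref{eq-lust}) to $Z=u(F)$, and write $z_k=uv_k$ and $z_k^*\circ u=w_k$ with $v_k,w_k\in F$. If $\gamma$ is a standard Gaussian vector in $F$, then
\[
\frac12\sum_j|J_j|a_j\le\tr A=\sum_k\langle Av_k,w_k\rangle\le C\sum_k\bE|\bar y^*(z_k)|\ \bE|z_k^*(u\gamma)|\le C\Lambda\,\ell(u)\,\bE\|\bar y^*\| .
\]
\eproof

The case $T=1$ is essentially the argument of \cite{FJ}, and gives a form of weak cotype 2.

\begin{corollary}\label{cor-weak}
For every $u:\ell_2^n\to X$, every random functional $x^*$ and every $k$,
\[
k\,s_k(x^*,u)\le C\Lambda\,\ell(u)\,(\bE\|x^*\|^2)^{1/2}.
\]
\end{corollary}

Inserting this into Lemma \ref{lem-scales}, we can treat many scales at once.

\begin{theorem}\label{thm-window}
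Assume (\ref{eq-delta}). Let $N\ge1$ and $n\le2^{N^{1/20}}$. If $u:\ell_2^n\to X$ satisfies $|uz|\le N^{-1/2}|z|$ for all $z$, then
\[
\pi_2(u)\le L^C\big(\ell(u)+N^{-1/4}\big).
\]
\end{theorem}

\bproof
Let $\bE\|x^*\|^2\le1$. The operator $\bE\,x^*\otimes x^*$ has trace at most 1. Hence $\bE\,x^*(x)^2\le N^{-1/2}|x|^2$ on a subspace $X_0$ of codimension at most $\sqrt N$. Let $P$ be the orthogonal projection onto $u^{-1}(X_0)$. Then
\[
\sum_ks_k(x^*,u(1-P))\le\|u(1-P)\|_{\HS}\le N^{-1/4}.
\]
Apply Lemma \ref{lem-scales} in $X_0$ to $uP$ and the sets $J_j=(2^{j-1},2^j]$. Since $s_1(x^*,uP)\le N^{-1/2}$, we get
\begin{equation}\label{eq-window}
\sum_ks_k(x^*,u)\le2N^{-1/4}+C\Lambda\,\ell(u)\,\bE\,\ell(v),
\end{equation}
where $M\le CN^{1/5}$ and $v:\ell_2^M\to X_0^*$ is given by $ve_m=M^{-1/2}y_m^*$.

Let $\Gamma$ be the Gram matrix of the $y_m^*$, viewed as vectors in $X_0$. Its diagonal entries are at most 2 and the others have second moment at most $2N^{-1/2}$. Therefore $\bE\|\Gamma\|\le2+2MN^{-1/4}\le C$. Fix the $y_m^*$, and let $w:\ell_2^M\to X_0$ satisfy $\ell(w)\le1$, so that $\|w\|_{\HS}\le1/\delta$. By Corollary \ref{cor-weak} for the uniform distribution on the $y_m^*$, and by the Hilbert--Schmidt bound, the $k$-th singular number of $v^*w$ is at most
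\[
\min\Big(\frac{C\Lambda}k,\ \frac{\|\Gamma\|^{1/2}}{\delta\sqrt{Mk}}\Big).
\]
Use the second bound for $k\le\delta^2M$ and the first for the other $k\le M$. This gives $\tr(v^*w)\le2\|\Gamma\|^{1/2}+C\Lambda\log(1/\delta)$. By (\ref{eq-K}) we have $\bE\,\ell(v)\le CL^2$. The theorem follows from (\ref{eq-window}) and (\ref{eq-sing}).
\eproof

\section{The Cotype 2 Estimate}
\label{sec-3}

We need a consequence of Burkholder's good-$\lambda$ inequality \cite[Section 21]{Bu}, whose short proof we recall.

\begin{lemma}\label{lem-mart}
Let $\xi=\sum d_t$ be a finite sum of real martingale differences of mean zero, and put
\[
V=\big(\sum d_t^2\big)^{1/2}+\big(\sum\bE(d_t^2\mid{\cal F}_{t-1})\big)^{1/2}.
\]
Then $\|\xi\one_{\{|\xi|>RV\}}\|_2\le CR^{-1}\|\xi\|_2$ for $R\ge8$.
\end{lemma}

\bproof
Let $\xi^*$ be the maximal function and let $a>0$. Start the martingale just after its modulus first exceeds $a$, and stop it just before its conditional square function exceeds $4a/R$. The resulting sum has second moment at most $(4a/R)^2\bP(\xi^*>a)$. Its modulus is at least $a/2$ on the event $\{|\xi|>2a,\ V\le4a/R\}$, which therefore has probability at most $64R^{-2}\bP(\xi^*>a)$. Multiply by $16a^2$, sum over $a=2^j$, $j\in{\mathbb Z}$, and use Doob's inequality.
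\eproof

For the next three lemmas we assume (\ref{eq-delta}) with $\delta$ below a small absolute constant, and $\Lambda\ge\lambda(X\oplus_2\ell_2)$. We also assume that $f$ is a random vector, and $G$ a Gaussian vector, such that
\begin{equation}\label{eq-setup}
|f|=1,\qquad\|f\|_{X^*}\le1,\qquad A:=\bE\,f\otimes f=\bE\,G\otimes G,\qquad\ell(G)\le2\delta .
\end{equation}
Our aim is to show that $\delta$ cannot be too small.

The eigenvalues $a_1\ge a_2\ge\dots$ of $A$ sum to 1, so $a_k\le1/k$. Define
\[
N_1=\lceil\delta^{-100}\rceil,\qquad N_{t+1}=\big\lfloor2^{N_t^{1/20}}\big\rfloor\ge N_t^{100}.
\]
Let $W_t$ be spanned by the eigenvectors with $N_t<k\le N_{t+1}$, and $W_0$ by those with $k\le N_1$. Let $f_t$, $G_t$ and $A_t$ be the corresponding parts of $f$, $G$ and $A$. The $G_t$ are independent, and $A_t\le N_t^{-1}\mathrm{Id}$ for $t\ge1$.

\begin{lemma}\label{lem-windows}
We have $\bE|f_0|^2\le L^C\delta$. There is a positive operator $B$ such that $\tr(BA)\le L^C\delta^2$, each $W_t$ is invariant under $B$, and $\|x\|^2\le\langle Bx,x\rangle$ for $x\in W_t$, $t\ge1$.
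\end{lemma}

\bproof
Since $s_k(f,A^{1/2})=a_k$, Corollary \ref{cor-weak} gives $a_k\le C\Lambda\delta/k$. Summing over $k\le N_1$ proves the first assertion. Theorem \ref{thm-window} and the first inequality of Corollary \ref{cor-gauss} give
\[
\sum_{t\ge1}\pi_2(A_t^{1/2})^2\le L^C\sum_{t\ge1}\big(\ell(G_t)^2+N_t^{-1/2}\big)\le L^C\delta^2 .
\]
Now apply (\ref{eq-pi}) on each $W_t$.
\eproof

\begin{lemma}\label{lem-signs}
If $x_t\in W_t$, $t\ge1$, are random vectors with $\bE\,x_t\otimes x_t\le A_t$ and with arbitrary joint distribution, then
\[
\bE\big\|\sum_tg_tx_t\big\|^2\le L^C\delta^c .
\]
\end{lemma}

\bproof
A change of density allows us to assume $\sum|x_t|^2\le1$ everywhere. For $s\ge1$ consider the random set
\[
S_s=\{t\mid 2^{-s}<|x_t|^2\le2^{1-s},\ N_t>2^{20s}\},
\]
which has at most $2^s$ elements, and put $Y_s=\sum_{t\in S_s}g_tx_t$. Let $s_0=\lfloor4\log_2(1/\delta)\rfloor$. The condition on $N_t$ excludes no index if $s\le s_0$, and at most $20s$ indices otherwise. So the excluded vectors satisfy $\sum|x_t|^2\le C\delta$.

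Given $(x_t)$, the $Y_s$ are independent Gaussian vectors with $\sigma(Y_s)^2\le2^{1-s}$. Using the triangle inequality for $s\le s_0$ and Corollary \ref{cor-gauss} for $s>s_0$, we obtain
\begin{equation}\label{eq-levels}
\bE\big\|\sum_tg_tx_t\big\|^2\le L^C\Big(\delta+\sum_s\bE\|Y_s\|^2\Big).
\end{equation}
Let $p_{s,m}=\bP(|S_s|=m)$. The events with $p_{s,m}<\delta^24^{-s}$ contribute at most $2\delta^2$ to the last sum.

Fix any other pair $(s,m)$ with $m\ge1$, and condition on $|S_s|=m$. Let $y_1,\dots,y_m$ be the vectors $2^{(s-1)/2}x_t$, $t\in S_s$, in uniformly random order. They are orthogonal and of Euclidean norm at most 1. Let $y$ have their common distribution and put $\beta=\beta_{s,m}=\bE\langle By,y\rangle$. For each $t$ which can occur,
\[
\bE\big(y\otimes y\,\one_{\{y\in W_t\}}\big)\le2^{3s}\delta^{-2}N_t^{-1}\mathrm{Id}\le N_t^{-4/5}\mathrm{Id} .
\]
Call $t$ rare if $\bP(y\in W_t)<N_t^{-1/5}$. The rare $t$ have total probability at most $\delta$. For any other $t$,
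\[
\bE(y\otimes y\mid y\in W_t)\le N_t^{-3/5}\mathrm{Id}\le(\delta/m)^2\mathrm{Id}.
\]

We now use Lemma \ref{lem-array} twice. First take $m$ independent copies $y^{(b)}$ of $y$. Condition on the indices $t_b$ with $y^{(b)}\in W_{t_b}$, and replace $y^{(b)}$ by zero if $t_b$ is rare. In the array of Lemma \ref{lem-array} the $b$-th column lies in the single space $W_{t_b}$, where $B$ dominates the norm. So the lemma applies with the parameter $m^{-1}\sum_b\bE(\langle By,y\rangle\mid y\in W_{t_b})$. Averaging over $(t_b)$ with Jensen's inequality and restoring the rare terms, we get
\[
\bE\big\|\sum_{b=1}^mg_by^{(b)}\big\|^2\le L^C(\beta+\delta)^cm .
\]
This is a bound for the columns of the array associated with $(y_1,\dots,y_m)$. A second application of the lemma gives, with new constants,
\[
\bE\big\|\sum_{b=1}^mg_by_b\big\|^2\le L^C(\beta+\delta)^cm .
\]
(For $\beta+\delta>1$ this is trivial.) Consequently
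\[
\sum_s\bE\|Y_s\|^2\le2\delta^2+L^C\sum_{s,m}p_{s,m}m2^{1-s}(\beta_{s,m}+\delta)^c .
\]
The weights $p_{s,m}m2^{1-s}$ sum to at most 2, and the weighted sum of the $\beta_{s,m}$ is at most $\tr(BA)$. Jensen's inequality, Lemma \ref{lem-windows} and (\ref{eq-levels}) finish the proof.
\eproof

It remains to remove the random signs. Here local unconditional structure is used once more, together with the fact that widely separated $f_t$ are almost martingale differences.

\begin{lemma}\label{lem-core}
Under (\ref{eq-setup}) we have $1/\delta\le(2\Lambda)^C$.
\end{lemma}

\bproof
It suffices to prove $1\le L^C\delta^c$. By Lemma \ref{lem-windows} we may thus assume $\bE|f_0|^2\le1/16$.

Partition the Euclidean unit ball of $W_t$ into at most $(5N_t)^{\dim W_t}$ cells of diameter at most $1/N_t$. Let ${\cal F}_t$ be generated by the cells containing $f_t,f_{t-3},f_{t-6},\dots$, only positive indices being used, and let ${\cal F}_t$ be trivial for $t\le0$. For $t\ge1$ the number of atoms of ${\cal F}_t$ is at most $(5N_t)^{N_{t+1}}\le N_{t+3}^{1/2}$. For any event $\Omega$ we have $|\bE f_t\one_\Omega|^2\le\bP(\Omega)/N_t$. Hence $\bE|\bE(f_t\mid{\cal F}_{t-3})|^2\le N_t^{-1/2}$. The vectors
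\[
d_t=\bE(f_t\mid{\cal F}_t)-\bE(f_t\mid{\cal F}_{t-3})\in W_t
\]
therefore satisfy $\bE|f_t-d_t|^2\le4N_t^{-1/2}$. They also satisfy $\bE\,d_t\otimes d_t\le A_t$. It follows that $\bE\langle\sum_td_t,f\rangle\ge1/2$. Restrict $t$ to a residue class modulo 3 for which $d=\sum_td_t$ satisfies $\bE\langle d,f\rangle\ge1/6$. Along this class the $d_t$ are martingale differences.

Take $z_k,z_k^*$ as in (\ref{eq-lust}) for $Z=X$. Put $\xi_k=z_k^*(d)$ and $\eta_k=\langle z_k,f\rangle$. Comparing covariances, we see that
\begin{equation}\label{eq-L2}
\sum_k\|\xi_k\|_2\|\eta_k\|_2\le C\sum_k\bE|z_k^*(G)|\ \bE|\langle z_k,G\rangle|\le C\Lambda\,\bE\|G\|\ \bE\|G\|_{X^*}\le C\Lambda .
\end{equation}
Let $V_k$ be the function which Lemma \ref{lem-mart} associates with $\xi_k$. On each atom $\Omega$ of ${\cal F}_{t-3}$ define
\[
d_t'=\sum_{\Omega'\subseteq\Omega}\e_{t,\Omega'}\,\bP(\Omega'\mid\Omega)^{1/2}\,d_t(\Omega'),
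\]
where $\Omega'$ runs over the atoms of ${\cal F}_t$ and the signs are new. Then $d_t'\in W_t$ has the same covariance as $d_t$. If $\bE'$ denotes integration over these signs and the $g_t$ only, Khintchine's inequality gives
\[
V_k\le C\,\bE'\big|z_k^*\big(\sum g_td_t\big)\big|+C\,\bE'\big|z_k^*\big(\sum g_td_t'\big)\big| .
\]
Since $\|f\|_{X^*}\le1$, it follows from (\ref{eq-lust}) and Lemma \ref{lem-signs} that
\[
\sum_k\bE\,V_k|\eta_k|\le C\Lambda\Big(\bE\big\|\sum g_td_t\big\|+\bE\big\|\sum g_td_t'\big\|\Big)\le L^C\delta^c .
\]
Finally, Lemma \ref{lem-mart} and (\ref{eq-L2}) give
\[
\frac16\le\sum_k\bE\,\xi_k\eta_k\le R\sum_k\bE\,V_k|\eta_k|+\frac CR\sum_k\|\xi_k\|_2\|\eta_k\|_2\le RL^C\delta^c+\frac{C\Lambda}R .
\]
Take for $R$ a large multiple of $\Lambda$.
\eproof

This brings us to the main result.

\begin{theorem}\label{thm-main}
Every Banach space $X$ satisfies $C_2(X)\le(2\lambda(X))^C$.
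\end{theorem}

\bproof
We first show that for finite dimensional $E$,
\begin{equation}\label{eq-plus}
C_2(E)\le\big(2\lambda(E\oplus_2\ell_2)\big)^C .
\end{equation}
Let $u:\ell_2^N\to E$ have $\pi_2(u)=1$ and $\ell(u)=\delta$. We may assume that $u$ is onto and that $\delta$ is small. Take non-zero vectors $x_i$ and a Euclidean norm $|\cdot|\ge\|\cdot\|$ which are extremal in (\ref{eq-pi}). Then $\sum\|x_i\|^2=1=\sum|x_i|^2$, so $\|x_i\|=|x_i|$ for every $i$. Let $f$ take the value $x_i/|x_i|$ with probability $|x_i|^2$. Renorm $E$ by
\[
\big((1-\delta^2)\|x\|^2+\delta^2|x|^2\big)^{1/2}.
\]
The new space embeds isometrically in $E\oplus_2\ell_2$ and satisfies (\ref{eq-delta}). Its unit ball contains the Euclidean ball and touches it at $f$, so $f$ has dual norm 1. Thus (\ref{eq-setup}) holds, and Lemma \ref{lem-core} proves (\ref{eq-plus}).

To remove the Hilbertian summand we may assume $\dim X=n<\infty$. Put $\Lambda=\lambda(X)$. Let $w$ be the identity map from the Euclidean structure of John's ellipsoid into $X$, and let $x^*$ be a random contact point with covariance $\mathrm{Id}/n$. Corollary \ref{cor-weak} with $k=n$ gives $\ell(w)\ge c\sqrt n/\Lambda$. By Dvoretzky's theorem, $X$ has a subspace $H$ of dimension $m\ge cn/\Lambda^2$ with a Euclidean norm such that $|x|\le\|x\|\le4|x|$. Put $r=\lfloor c_1m\rfloor$, with $c_1$ a small absolute constant.

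Let $E\subseteq X$ with $1\le\dim E\le r$. For $0<\eta<1$, an $\eta$-net in the ball of radius 5 of $E$ shows that
\[
\{x\in H\mid |x|=1,\ \dist(x,E)\le\eta\}
\]
is covered by $(C/\eta)^r$ sets of diameter at most $4\eta$. Its normalized measure is at most $(C/\eta)^r(C\eta)^{m-1}$, which is below $1/2$ for a suitable absolute $\eta$. Dvoretzky's theorem for the seminorm $\dist(\cdot,E)$ now gives an $r$-dimensional subspace of $H$ on which $\dist(x,E)\ge c|x|$. So $E\oplus_2\ell_2^r$ is $C$-isomorphic to a subspace of $X$. Every finite dimensional subspace of $E\oplus_2\ell_2$ is isometric to the $\ell_2$-sum of a Euclidean space and a subspace of $E\oplus_2\ell_2^r$. Hence $\lambda(E\oplus_2\ell_2)\le C\Lambda$, and $C_2(E)\le(2\Lambda)^C$ by (\ref{eq-plus}).

Now let $u:\ell_2^N\to X$ and $\bE\|x^*\|^2\le1$. Let $P$ be the orthogonal projection onto the first $r$ singular directions of $z\mapsto x^*(uz)$. By (\ref{eq-sing}) and Corollary \ref{cor-weak},
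\[
\sum_ks_k(x^*,u)\le\pi_2(uP)+C\Lambda\,\ell(u)\sum_{r<k\le n}\frac1k\le(2\Lambda)^C\ell(u).
\]
Another use of (\ref{eq-sing}) completes the proof.
\eproof

\section{Characterizations of Hilbert Space}
\label{sec-4}

We start with the finite dimensional statement.

\begin{theorem}\label{thm-finite}
If all subspaces and all quotients of an $n$-dimensional space $X$ have l.u.st.\ constant at most $\Lambda$, then $d(X,\ell_2^n)\le(2\Lambda)^C$.
\end{theorem}

\bproof
By duality $\lambda(X^*)\le\Lambda$. Put $d=d(X,\ell_2^n)$. The Gaussian type 2 constant of $X$ is at most $K(X)C_2(X^*)$. Kwapie\'n's theorem \cite{Kw} and Theorem \ref{thm-main} give
\[
d\le K(X)C_2(X^*)C_2(X)\le(2\Lambda)^C\log(1+d),
\]
which implies the estimate.
\eproof

The passage to infinite dimensions uses a standard gliding hump argument.

\begin{lemma}\label{lem-uniform}
Let $X$ be a Banach space.
\begin{itemize}
\item[(i)] If every separable subspace of $X$ has l.u.st., then $\lambda(X)<\infty$.
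\item[(ii)] If every quotient of $X$ has l.u.st., then $\lambda(X^*)<\infty$.
\item[(iii)] If $\lambda(X)<\infty$, then $X$ is $K$-convex.
\end{itemize}
\end{lemma}

\bproof
If $Y$ has codimension $r$ and $E$ is finite dimensional, then $\lust(E)$ is bounded in terms of $r$ and $\lust(E\cap Y)$. So the property $\lambda=\infty$ passes to subspaces of finite codimension.

(i) Suppose $\lambda(X)=\infty$. Choose successively finite dimensional spaces $E_n\subseteq X$ and $F_n\subseteq X^*$ such that $\lust(E_n)\ge n$, the space $E_n$ annihilates $F_1,\dots,F_{n-1}$, and $F_n$ is 2-norming for $E_1+\dots+E_n$. The $E_n$ are uniformly complemented in their closed span, which therefore fails l.u.st.

(ii) If $\lambda(X^*)=\infty$, make the same choice with $E_n\subseteq X^*$ and $F_n\subseteq X$. The $E_n$ are then uniformly complemented in their weak$^*$ closed span. This is the dual of a quotient of $X$, and that quotient fails l.u.st.

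(iii) Otherwise $\ell_1$ is finitely representable in $X$ by Pisier's theorem \cite{P1}. So is $\ell_{3/2}\oplus_2\ell_2$, up to a constant, since it embeds in $L_1$. As $\ell_{3/2}$ is $K$-convex, this contradicts Theorem \ref{thm-gauss} applied to normalized standard Gaussian vectors on large disjoint sets of coordinates of $\ell_{3/2}$.
\eproof

\begin{theorem}\label{thm-hilbert}
Let $X$ be a Banach space.
\begin{itemize}
\item[(i)] If every separable subspace of $X$ has l.u.st., then $X$ is of cotype 2.
\item[(ii)] If every quotient of $X$ has l.u.st., then $X$ is of type 2.
\item[(iii)] $X$ is isomorphic to a Hilbert space if and only if all its subspaces and all its quotients have l.u.st.
\end{itemize}
In particular, an infinite dimensional space whose subspaces and quotients all have unconditional bases is isomorphic to $\ell_2$.
\end{theorem}

\bproof
Statement (i) follows from Lemma \ref{lem-uniform} and Theorem \ref{thm-main}. In (ii) the same results show that $X^*$ is $K$-convex and of cotype 2, so that $X$ is of type 2. Kwapie\'n's theorem then gives (iii).
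\eproof

By (i), the quotients can be omitted when $X$ is of type 2. For unconditional bases the same is true of weak Hilbert spaces.

\begin{corollary}
Every weak Hilbert space which is not isomorphic to a Hilbert space has a separable subspace without an unconditional basis.
\end{corollary}

\bproof
It is enough to show that a separable infinite dimensional weak Hilbert space $X$, all of whose subspaces have unconditional bases, is isomorphic to $\ell_2$. By the results above $X$ is $K$-convex and of cotype 2. Also $\lambda(X\oplus_2\ell_2)<\infty$, as in the proof of Theorem \ref{thm-main}.

Let $(e_i)$ be a normalized unconditional basis of $X$. By cotype 2 it dominates the unit vector basis of $\ell_2$. Weak Hilbert spaces have property (H) \cite[Chapter 14]{P2}, so there is an $M$ with $\|\sum_{i\in J}\pm e_i\|\le M|J|^{1/2}$ for all finite sets $J$. Put
\[
G_s=2^{-s/2}\sum_{2^{s-1}\le i<2^s}g_ie_i .
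\]
Up to constants depending on $X$, we have $\ell(G_s)\approx1$ and $\sigma(G_s)\lesssim s2^{-s/2}$. So Theorem \ref{thm-gauss} applies to the normalized $G_s$ for all large $s$. For finitely supported $x_1\ge x_2\ge\dots\ge0$ we obtain
\[
\big\|\sum_ix_ie_i\big\|\lesssim\ell\big(\sum_s2^{s/2}x_{2^{s-1}}G_s\big)\lesssim\big(\sum_s2^sx_{2^{s-1}}^2\big)^{1/2}\lesssim|x| .
\]
The constants are unchanged by permutations of the basis. Hence $(e_i)$ is equivalent to the unit vector basis of $\ell_2$.
\eproof

\bremark
The conclusion of Theorem \ref{thm-hilbert}(i) can be put in the language of \cite{GJN}. Every operator from an $L_\infty$-space into a space of cotype 2 is 2-summing. So by \cite[Theorem 1.3(ii)]{GJN}, if all subspaces of $X$ have l.u.st., then they all have $\GL(1,2)$.

\end{document}
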